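# OPTIMAL REGRET OF THE GENERAL MAXIMUM LIKELIHOOD EMPIRICAL BAYES ESTIMATOR OF NORMAL MEANS

Claude

*Autonomous unpublished manuscript*

We prove an oracle inequality for the general maximum likelihood empirical Bayes (GMLEB) estimator of an arbitrary deterministic vector of normal means. Its total risk exceeds that of the best separable rule by at most a universal multiple of $\int\log^{3/2}\{1+\sum_i\varphi(x-\theta_i)\}\,dx$. The average regret is thus of order $(\log n)^2/n$ for sub-Gaussian means and $n^{-p/(1+p)}$ in weak $\ell_p$ balls. A further argument gives $(\log n/\log\log n)^2/n$ for bounded means. All three rates are minimax. We also find the exact upper limit on the radii of $\ell_p$ balls in which the GMLEB is adaptively minimax.

**1. Introduction.** We study the cost of learning the prior in the compound estimation of normal means. Following Robbins [10], the benchmark is the best separable rule, which applies one fixed function to every observation. The GMLEB imitates this rule by inserting the Kiefer–Wolfowitz estimate [6] of the distribution of the means into the Bayes formula.

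Jiang and Zhang [5] proved that, for means of order $\sqrt{\log n}$, the square root of its average risk exceeds that of the benchmark by $O(\{(\log n)^5/n\}^{1/2})$. They obtained similar bounds under moment conditions and deduced ratio optimality and adaptive minimaxity. For the difference of the risks themselves, their inequality gives only the order $n^{-1/2}$, up to logarithms, when the benchmark is of order one.

Later work has followed three lines. The first concerns lower bounds. For i.i.d. means, Polyanskiy and Wu [9] showed that the regret is at least of order $(\log n/\log\log n)^2/n$ for bounded priors and $(\log n)^2/n$ for sub-Gaussian priors.

The second concerns upper bounds for i.i.d. data. Chen and Wu [1] sharpened the comparison of regret with Hellinger distance and determined the minimax regret for bounded priors. Hundrieser and Manole [4] obtained sharp Hellinger rates for the maximum likelihood estimator (MLE) and deduced its regret optimality for bounded priors. For sub-Gaussian priors this route gives $(\log n)^2(\log\log n)^2/n$. Minimax score estimation under tail constraints is the subject of [12]. We have seen only parts of [4, 12] and claim no priority for i.i.d. minimax rates as such.

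The third line concerns localization. Saha and Guntuboyina [11] gave bounds that adapt to the support of the means. Han, Martínez León and Qian [3] used local perturbations of the MLE to obtain local Hellinger bounds, up to logarithmic factors, for arbitrary mixing distributions.

We prove rate-optimal bounds for the unconstrained GMLEB with deterministic means, evaluated on the data used to fit it. We know of no earlier such bound. Our main inequality controls the difference of the risks and assumes nothing about the means.

As in [3], we use more than the comparison of the fitted likelihood with the true one. The new device is a multiplier of the mixing measure that acts on the estimation error like a second derivative. Inserted into the first-order conditions, it controls the error in the score directly, without the loss incurred in passing through the Hellinger distance.

Section 2 states the results. Section 3 constructs the multiplier, Section 4 proves the oracle inequality, and Section 5 discusses what remains open. The remaining proofs are in the Appendix.

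**2. Formulation and main results.** Let $X_i\sim N(\theta_i,1)$, $i\le n$, be independent, with $\boldsymbol\theta\in\mathbb R^n$ deterministic. Let $\varphi$ be the standard normal density. We write $a\lesssim b$ if $a$ is at most a constant multiple of $b$, and $a\asymp b$ if also $b\lesssim a$. The letter $A$ denotes constants that may change from line to line.

2.1. *The GMLEB and its regret.* For a prior $G$, let $f_G=\varphi*G$. The Bayes rule is $t_G^*(x)=x+f_G'(x)/f_G(x)$, and $R^*(G)$ denotes its Bayes risk. If $G_n$ is the empirical distribution of the means, then $t^*=t^*_{G_n}$ is the best separable rule and has average risk $R^*(G_n)$. The regret of an estimator is
$$r_{n,\boldsymbol\theta}(\widetilde{\boldsymbol\theta})=n^{-1}E\|\widetilde{\boldsymbol\theta}-\boldsymbol\theta\|^2-R^*(G_n).$$

The *exact GMLEB* is $\widehat{\boldsymbol\theta}=t^*_{\widehat G}(\mathbf X)$, where $\widehat G$ maximizes $\prod_if_G(X_i)$ over all distributions. The function
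$$D(u)=\frac1n\sum_{i=1}^n\frac{\varphi(X_i-u)}{f_{\widehat G}(X_i)}$$
is then at most 1, with equality on the support of $\widehat G$ [8]. More generally, we allow any $\widehat G$ satisfying
$$\sup_uD(u)\le1+\frac{\log n}{n},\qquad D\ge\frac12\ \text{ on the support of }\widehat G.\tag{2.1}$$

2.2. *An oracle inequality.* Define
$$K(\boldsymbol\theta)=\int\log^{3/2}\Big\{1+\sum_{i=1}^n\varphi(x-\theta_i)\Big\}\,dx .$$

THEOREM 1. *Let $\widehat{\boldsymbol\theta}=t^*_{\widehat G}(\mathbf X)$ with $\widehat G$ satisfying (2.1). There is a universal constant $A_0$ such that, for all $n\ge1$ and $\boldsymbol\theta\in\mathbb R^n$,*
$$r_{n,\boldsymbol\theta}(\widehat{\boldsymbol\theta})\le A_0K(\boldsymbol\theta)/n.\tag{2.2}$$
*Moreover, both $\|\widehat{\boldsymbol\theta}-t^*(\mathbf X)\|^2$ and $\|\widehat{\boldsymbol\theta}-\boldsymbol\theta\|^2-\|t^*(\mathbf X)-\boldsymbol\theta\|^2$ have second moments at most $A_0^2K^2(\boldsymbol\theta)$.*

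REMARK 1. The infimum defining $R^*$ makes it concave. For means drawn i.i.d. from $G$ we therefore have $ER^*(G_n)\le R^*(G)$, and the regret against $R^*(G)$ is at most $A_0EK/n$. For sub-Gaussian $G$,
$$EK\lesssim(\log n)^2+n\int_{|x|>A\sqrt{\log n}}f_G\lesssim(\log n)^2 .$$
Thus the GMLEB attains the lower bound of [9].

2.3. *Minimax regret.* For bounded means, (2.2) can be improved slightly. The next theorem is the compound counterpart of the result of [4].

THEOREM 2. *For fixed $M$ and $n\ge3$, the exact GMLEB satisfies*
$$\sup_{\|\boldsymbol\theta\|_\infty\le M}r_{n,\boldsymbol\theta}(\widehat{\boldsymbol\theta})\lesssim\frac1n\Big(\frac{\log n}{\log\log n}\Big)^2,$$
*with a constant depending only on $M$.*

Let $\Theta^w_{p,C}$ be the weak $\ell_p$ ball of vectors with $\#\{i:|\theta_i|>x\}\le n(C/x)^p$ for all $x>0$. Put $T=(nC^p)^{1/(1+p)}$.

THEOREM 3. *Let $\widehat{\boldsymbol\theta}$ be the exact GMLEB and $\Theta$ a class in Table 1. For large $n$, both $\sup_\Theta r_{n,\boldsymbol\theta}(\widehat{\boldsymbol\theta})$ and $\inf_{\widetilde{\boldsymbol\theta}}\sup_\Theta r_{n,\boldsymbol\theta}(\widetilde{\boldsymbol\theta})$ have the order in the middle column. The constants depend only on the parameters described as fixed.*

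TABLE 1. *Orders of the regret. The last column is the bound of [5] on the squared excess of the root risk.*

| Class | Minimax regret | Bound in [5] |
|---|---|---|
| $\Vert\boldsymbol\theta\Vert_\infty\le M$, fixed $M>0$ | $(\log n/\log\log n)^2/n$ | $(\log n)^5/n$ |
| $\Vert\boldsymbol\theta\Vert_\infty\le M$, $\sqrt{\log n}\le M\le n$ | $M\log^{3/2}(1+n/M)/n$ | $M(\log n)^{9/2}/n$ |
| $\sum_ie^{\vert\theta_i/\sigma\vert^\alpha}\le2n$, fixed $\sigma>0$, $0<\alpha\le2$ | $(\log n)^{3/2+1/\alpha}/n$ | $(\log n)^{9/2+1/\alpha}/n$ |
| $\Theta^w_{p,C}$, fixed $p>0$, $(\log n)^2\le T\le n$ | $(C/n)^{p/(1+p)}$ | $(C/n)^{p/(1+p)}(\log n)^{4+p/(2+2p)}$ |

2.4. *Ratio optimality and adaptive minimaxity.* Let $\Theta_{p,C}=\{\boldsymbol\theta:\sum_i|\theta_i|^p\le nC^p\}$. An estimator is asymptotically minimax in these balls if the ratio of its maximum risk to the minimax risk tends to one.

THEOREM 4. (i) *Under (2.1), the ratio of the average risk of $\widehat{\boldsymbol\theta}$ to $R^*(G_n)$ is at most $1+o(1)$ whenever $nR^*(G_n)/K(\boldsymbol\theta)\to\infty$. This holds if, for some constants $b_n$,*
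$$\frac{nR^*(G_n)}{(\sqrt{\log n}\vee\max_i|\theta_i-b_n|)(\log n)^{3/2}}\to\infty .$$

(ii) *Fix $0<p<\infty$ and suppose $n^{1/(p\wedge2)}C_n/(\log n)^{1/2+1/(p\wedge2)}\to\infty$. The exact GMLEB is asymptotically minimax in $\Theta_{p,C_n}$ if and only if $C_n/n\to0$.*

REMARK 2. Theorem 1 of [5] has $9/2$ in place of $3/2$ in (i). Theorem 2 there requires $C_n(\log n)^{9/2+4/p}/n\to0$. For $p<2$, it also has the exponent $1/2+4/p+3/p^2$ in place of $1/2+1/p$.

**3. Normal mixtures on a local scale.** This section is deterministic. Put $H_0=nG_n$, $H=n\widehat G$, $\nu=H-H_0$, $N=\sum_i\delta_{X_i}$ and
$$f=\varphi*H_0,\qquad g=\varphi*H,\qquad F=g-f,\qquad w=1+f+g.$$
Condition (2.1) implies that, for all $i$ and all intervals $I$,
$$g(X_i)\ge1/6,\qquad H(I)\le4N(I+[-3,3]).\tag{3.1}$$
The first bound follows from $D(X_i)\le2$. For the second, let $p_i(u)=\varphi(X_i-u)/g(X_i)$. Since
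$$\sum_ip_i(u)e^{\pm3(X_i-u)}=e^{9/2}D(u\pm3)\le2e^{9/2},$$
we have $\sum_{|X_i-u|\le3}p_i(u)\ge1/4$ on the support of $H$. Now integrate over $I$, using $\int p_i\,dH=1$. In particular, $\nu$ has compact support.

3.1. *The scale.* Let $0<\delta\le1/10$. Implied constants are independent of $\delta$ until it is fixed in Section 4.1. Let $Q=H_0+N$ and $I_j=[j,j+1)$. Put $a_j=\{\log(eQ(I_j))\}^{1/2}$ if $Q(I_j)>0$, and $a_j=0$ otherwise. Define
$$\mu(x)=\max_{j:\,a_j>0}\frac{a_j^2}{a_j+\delta|x-j|},\qquad\lambda=\mu\vee1,\qquad q=(\mu\wedge1)^{12}.$$
Each function in the maximum, and hence $\mu$ and $\lambda$, satisfies
$$\mu(x)\ge\mu(y)^2/\{\mu(y)+\delta|x-y|\}.\tag{3.2}$$
Thus $\lambda$ is $\delta$-Lipschitz and
$$\frac{\lambda(y)}{\lambda(x)}\vee\frac{\lambda(x)}{\lambda(y)}\le1+\frac{|x-y|}{\lambda(x)},\qquad\lambda(y)\le\lambda(x)+\sqrt{\lambda(x)|x-y|}.\tag{3.3}$$
Also, $\log q$ is 12-Lipschitz and $\lambda^3q^{1/4}=\mu^3$. We have $\int\mu^3\gtrsim\max_ja_j^4$ and $\int\mu^3\gtrsim\#\{j:a_j>0\}$. Since $Q$ has mass at least $n$,
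$$\textstyle\int\mu^3\gtrsim\log^2(en).\tag{3.4}$$

If $a_j>0$, then $Q(I_j)\le e^{2\lambda(x)^2+2\delta^2(x-j)^2}$ and $q(x)\ge(1+|x-j|)^{-12}$. With (3.1), this gives the first of the following bounds, for $W=H_0$ or $W=H$:
$$\int e^{-(x-u)^2/4}W(du)\lesssim e^{2\lambda^2}q,\qquad\int|u-x|^k\varphi(x-u)W(du)\lesssim\lambda^k(\varphi*W+q).\tag{3.5}$$
The right sides are evaluated at $x$, and $k$ is fixed. The second bound follows from the first by splitting at $|u-x|=5\lambda(x)$. In particular, $f+g\lesssim q$ wherever $q<1$ or $f+g\le1$. Moreover,
$$0\le\log w\lesssim\lambda^2,\qquad|w'|\lesssim\lambda w,\qquad0\le V:=1+(\log w)''\lesssim\lambda^2 .$$
Here $V\ge0$ because $V$ is the posterior variance for the mixing measure $du+H_0+H$. Integration gives $\int_{-t}^tV(x+y)\,dy\lesssim\lambda(x)+t$.

Define the local frequency
$$\omega(x)=\lambda(x)+\int\log_+\{\lambda(x)/|y|\}\,V(x+y)\,dy,$$
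so that $\lambda\le\omega\lesssim\lambda^3$. Partition the line into *blocks* $[y_j,y_{j+1})$, $j\in\mathbb Z$, with $y_{j+1}=y_j+2\lambda(y_j)$. Minkowski's inequality gives, for fixed $k\ge1$,
$$\int_{y_j}^{y_{j+1}}\omega^k\lesssim\lambda(y_j)^{k+1}.\tag{3.6}$$

3.2. *A Bernstein inequality.* Let
$$\mathcal Mh(x)=\sup_{t>0}\frac1{2t}\int_{-t}^te^{-|y|/\lambda(x)}|h(x+y)|\,dy .$$
By (3.3), for each real $b$, $\lambda^b\mathcal Mh$ is at most a constant times the Hardy–Littlewood maximal function of $\lambda^bh$. Hence $\mathcal M$ is bounded on $L^r(\lambda^b\,dx)$ for all $r>1$ and all $b$. If $k\ge0$ is even and nonincreasing on $(0,\infty)$, then
$$\int k(y)e^{-|y|/\lambda(x)}|h(x+y)|\,dy\le\|k\|_1\mathcal Mh(x).\tag{3.7}$$
For a function $S$, write $S^\sharp=\mathcal M(S/\sqrt w)+q$.

LEMMA 1. *Let $S=\varphi*\sigma$, where $\sigma$ is a signed measure with $|\sigma|\le A\lambda^2(H+H_0)$. There is $A_1\ge1$, depending only on $A$, such that for real $x,x',y$ with $|x'-x|\le1/\omega(x)$,*
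$$e^{-y^2/2}|S(x'+iy)|\le A_1\sqrt{w(x)}\,S^\sharp(x)\,e^{A_1\omega(x)|y|}.$$
*Consequently, by Cauchy's formula, $|S^{(k)}|\lesssim\omega^k\sqrt w\,S^\sharp$.*

The proof uses harmonic majorants, a classical tool in weighted approximation [7]. Weighted Bernstein inequalities were brought to empirical Bayes in [1].

3.3. *The multiplier.* Write $F_c=\varphi*(c\nu)$. The multiplier $c(u)=-u^2$ gives $F_c=-F''$ plus terms of lower order, but those terms grow with $|x|$. We therefore join parabolic arcs and smooth the corners. The next lemma controls one corner. It uses $m(x)=x+w'(x)/(2w(x))$, which satisfies $m'\ge1/2$ and $|m(x)-x|\lesssim\lambda(x)$.

LEMMA 2. *Let $z\in\mathbb R$, $b=m(z)$ and $\tau=2A_1\omega(z)$, with $A_1$ as in Lemma 1 for $S=F$. Put*
$$h(y)=\frac{(1-e^{-\tau y})^5}{y^2},\qquad\kappa(v)=\frac2\pi\int_0^\infty\cos(vy)h(y)\,dy .$$
*Then $|\kappa(v)|\lesssim\tau(1+|v|/\tau)^{-4}$. Let $d=|x-z|$, and let $s=1$ if $x\ge z$ and $s=-1$ otherwise. Then*
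$$\Big|\int\{|u-b|-s(u-b)+\kappa(u-b)\}\varphi(x-u)\nu(du)\Big|\lesssim\tau\sqrt{w(x)}\Big\{\frac{F^\sharp(x)}{(1+d/\tau)^4}+e^{-d^2/8}F^\sharp(z)\Big\}.$$

PROPOSITION 1. *Let $\ell=\lambda^2/\delta$. There is a continuous function $c$ such that $|c-\ell|\lesssim\lambda^2$ and, almost everywhere,*
$$|F_c-\ell F+F''|\lesssim\lambda|F'|+\lambda^2\sqrt w\,\mathcal MF^\sharp .$$

PROOF. By (3.6) and Markov's inequality, the left half of the $j$th block contains a point $z_j$ at which $\omega\lesssim\lambda$ and $F^\sharp$ is at most four times its average over that half. Let $\lambda_j=\lambda(z_j)$, and take $b_j,\tau_j,\kappa_j$ from Lemma 2. Then $z_{j+1}-z_j\ge1$, and each of $\tau_j$, $z_{j+1}-z_j$ and $b_{j+1}-b_j$ is of order $\lambda_j$.

For $|x-y|>\lambda(x)$, (3.3) gives $\lambda(y)\le2\sqrt{\lambda(x)|x-y|}$. Therefore
$$\sum_j\frac{\lambda_j^2}{(1+|x-z_j|/\lambda_j)^4}\lesssim\int\frac{\lambda(y)\,dy}{(1+|x-y|/\lambda(y))^4}\lesssim\lambda(x)^2.\tag{3.8}$$

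Let $\Gamma$ be the piecewise linear interpolant of $u^2+\ell(u)$ at the points $b_j$. Let $\Gamma_j$ be the affine function agreeing with $\Gamma$ on $[b_j,b_{j+1}]$. Since $|\ell'|\le2\lambda$, its slope is $2b_j+O(\lambda_j)$. The jump $2\alpha_j$ of $\Gamma'$ at $b_j$ is thus $O(\lambda_j)$. Define
$$c(u)=\Gamma(u)-u^2+\sum_l\alpha_l\kappa_l(u-b_l).$$
Since $|b_l-z_l|\lesssim\lambda_l$, Lemma 2 and (3.8) give $|c-\ell|\lesssim\lambda^2$.

Fix $x\in[z_j,z_{j+1})$. With $s_l=1$ for $l\le j$ and $s_l=-1$ otherwise,
$$c(u)=\Gamma_j(u)-u^2+\sum_l\alpha_l\{|u-b_l|-s_l(u-b_l)+\kappa_l(u-b_l)\},$$
where the series converges locally uniformly. Also,
$$\Gamma_j(u)-u^2=\ell(x)+O(\lambda_j^2)+O(\lambda_j)(u-x)-(u-x)^2,$$
with coefficients not depending on $u$. Against $\varphi(x-u)\nu(du)$, the functions $1$, $u-x$ and $(u-x)^2$ integrate to $F$, $F'$ and $F''+F$. This produces $\ell F-F''$ with an error of the stated size.

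Apply Lemma 2 to each term of the series, with $d_l=|x-z_l|$. The terms containing $F^\sharp(x)$ are summed by (3.8). For the others, $\lambda_l\le\lambda(x)+d_l$, and the choice of $z_l$ gives
$$F^\sharp(z_l)\lesssim(1+d_l)e^{3d_l}\mathcal MF^\sharp(x).$$
The $z_l$ are 1-separated, so $\sum_l\lambda_l^2e^{-d_l^2/8}F^\sharp(z_l)\lesssim\lambda(x)^2\mathcal MF^\sharp(x)$. □

**4. Proof of the oracle inequality.** Define two random signed measures and an energy:
$$Z_1=N-f\,dx,\qquad Z_2=\sum_i\{t^*(X_i)-\theta_i\}\delta_{X_i},\qquad\mathcal E=\int\frac{\lambda^2F^2+(F')^2}{w}.$$
Both measures have mean zero. For $Z_2$ this is the identity $\sum_i\{t^*(x)-\theta_i\}\varphi(x-\theta_i)=0$.

4.1. *The first-order conditions.* Let $\widetilde g=\max(g,f/2,1/6)$, so that $\widetilde g\asymp w$ and $|\widetilde g'|\lesssim\lambda w$.

PROPOSITION 2. *For a sufficiently small universal $\delta$ and the multiplier $c$ of Proposition 1,*
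$$\mathcal E\lesssim\int\mu^3+\Big|\int\frac{F_c}{\widetilde g}\,dZ_1\Big| .$$

PROOF. For small $\delta$ we have $0\le c\le\bar c:=2\log(2en)/\delta$. By (2.1) and $\int D\,dH=n$, both $\int c(1-D)\,dH$ and $\int c(D-1)\,dH_0$ are at most $\bar c\log n$. Hence
$$\int F_c\,dx-\int\frac{F_c}g\,dN=\int c(1-D)\,d\nu\le2\bar c\log n.$$

We may replace $g$ by $\widetilde g$ on the left. Indeed, if they differ at a data point $x$, then $f>2g\ge1/3$ there. Since $|c(u)-\ell(x)|\lesssim\lambda(x)^2+(u-x)^2$, (3.5) gives
$$F_c\le(\ell+A\lambda^2)g-(\ell-A\lambda^2)f\le0$$
at $x$, for small $\delta$.

Let $\psi=\max(F,-f/2)/\widetilde g$. It equals $1-f/\widetilde g$ unless $\max(g,f/2)<1/6$. In that case the two differ by at most one, and $|F_c|\lesssim\lambda^2q/\delta$. Using (3.4), we obtain
$$\int F_c\psi\le\int\frac{F_c}{\widetilde g}\,dZ_1+\frac A\delta\int\mu^3.\tag{4.1}$$

It remains to bound the left side from below. We have $F\psi\asymp F^2/w$ and $|\psi|\lesssim|F|/w$. Where $F>-f/2$, $\psi'=F'/\widetilde g-\psi\widetilde g'/\widetilde g$. Elsewhere $f+g\le3|F|$, and (3.5) gives $|F'|+w|\psi'|\lesssim\lambda(|F|+q)$. In both cases, almost everywhere,
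$$F'\psi'\ge A^{-1}(F')^2/w-A\lambda^2(F^2/w+q^2).$$
Now use Proposition 1 and $-\int F''\psi=\int F'\psi'$. The error terms are handled by the Cauchy–Schwarz inequality and the boundedness of $\mathcal M$ on $L^2(\lambda^2dx)$. The result is
$$\int F_c\psi\ge\Big(\frac1{A\delta}-A\Big)\int\frac{\lambda^2F^2}w+\frac1A\int\frac{(F')^2}w-A\int\mu^3,$$
with $A$ independent of $\delta$. Fix $\delta$ small and apply (4.1). □

4.2. *The stochastic terms.* Let $\mu_0,\lambda_0,q_0$ be defined as $\mu,\lambda,q$ but with $Q=H_0$. They are deterministic, and $\mu_0\le\mu$. They satisfy (3.2)–(3.4), and (3.5) for $W=H_0$.

Starting at the origin, cut the line into *cells* whose length is the value of $1/\lambda_0$ at the inner endpoint. For $x$ in a cell $I$, put
$$\eta_l(x)=|Z_l(I)|+|Z_l(I\cap(-\infty,x])|,\qquad\eta=\eta_1+\eta_2/\lambda_0 .$$
Integration by parts on each cell gives, for bounded Lipschitz $\phi$,
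$$\Big|\int\phi\,dZ_l\Big|\lesssim\int\eta_l\,(\lambda_0|\phi|+|\phi'|)\,dx.\tag{4.2}$$
Let $U=\{f>\lambda_0\}$. On $U$ we have $\mu_0\gtrsim1$, by (3.5). Define
$$\Xi=\int\mu^3+\int_{U^c}\lambda^3\eta+\int_U\lambda^5\eta^4/f^2 .$$

LEMMA 3. *With $K=K(\boldsymbol\theta)$, we have $\int\mu_0^3\lesssim K$ and $E\Xi^2\lesssim K^2$.*

Put $\bar\omega=\{\mathcal M(\omega^6)\}^{1/6}$ and $B=[\mathcal M\{(\mathcal MF^\sharp)^{3/2}\}]^{2/3}$. Almost everywhere, $\omega\le\bar\omega$ and $F^\sharp\le\mathcal MF^\sharp\le B$.

PROPOSITION 3. *Suppose $0\le\Psi\lesssim\lambda^3$ on $\mathbb R$ and $\Psi\lesssim\bar\omega^3B/\sqrt w$ on $U$, almost everywhere. Then $\int\eta\Psi\lesssim\sqrt{\Xi(\mathcal E+\Xi)}$.*

PROOF. The integral over $U^c$ is $O(\Xi)$. Boundedness of $\mathcal M$ gives $\int\lambda^2B^2\lesssim\mathcal E+\Xi$. By the Cauchy–Schwarz inequality, it suffices to bound
$$\int_U\frac{\bar\omega^6\eta^2}{\lambda^2f}\le\int_U\frac{\bar\omega^{12}}{\lambda^9}+\int_U\frac{\lambda^5\eta^4}{f^2}$$
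by $O(\Xi)$. The last term is part of $\Xi$. Since $\omega\lesssim1$ where $\mu\le1$, boundedness of $\mathcal M$ on $L^2(\lambda^{-9}dx)$ gives
$$\int_U\bar\omega^{12}\lambda^{-9}\lesssim|U|+\int_{\mu>1}\omega^{12}\lambda^{-9}.$$
We have $|U|\lesssim\int\mu^3$. On a block meeting $\{\mu>1\}$, $\mu\asymp\lambda(y_j)$ by (3.2). Thus (3.6) bounds the last integral by $O(\int\mu^3)$. □

4.3. *Proof of Theorem 1.* By Proposition 1 and Lemma 1, $|F_c|\lesssim\omega^2\sqrt w\,\mathcal MF^\sharp$. Apply Lemma 1 to $S=F_c$ and use Hölder's inequality inside $\mathcal M$:
$$|F_c'|\lesssim\omega\sqrt w\,\{\mathcal M(\omega^2\mathcal MF^\sharp)+q\}\lesssim\bar\omega^3\sqrt w\,B .$$
Also, $\lambda|F_c|+|F_c'|\lesssim\lambda^3w$ by (3.5). Hence Proposition 3 applies to $\Psi=\lambda|\phi|+|\phi'|$ with $\phi=F_c/\widetilde g$. Proposition 2 and (4.2) then give $\mathcal E\lesssim\sqrt{\Xi(\mathcal E+\Xi)}$. Since $\mathcal E$ is finite,
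$$\mathcal E\lesssim\Xi.\tag{4.3}$$

Let $\bar f=f\vee(1/6)$, $\bar g=g\vee(1/6)$ and $\Delta=g'/\bar g-f'/\bar f$. By (3.5), $\lambda|\Delta|+|\Delta'|\lesssim\lambda^2$. If $\bar g\ge\bar f$, write
$$\Delta=F'/\bar g-(f'/\bar f)(\bar g-\bar f)/\bar g,$$
and argue symmetrically otherwise. This gives $|\Delta|\lesssim(|F'|+\lambda|F|)/w$, so $\int\Delta^2f\lesssim\mathcal E$.

On $U$, either $g<f/2$, in which case $|F|\gtrsim w$, or
$$\Delta'=\frac{F''}g-\frac{f''}f\frac Fg-\Big(\frac{g'}g+\frac{f'}f\Big)\Delta .$$
In both cases Lemma 1 gives $\lambda|\Delta|+|\Delta'|\lesssim\omega^2F^\sharp/\sqrt w$. Proposition 3 therefore applies to $\Psi=\lambda(\lambda|\Delta|+|\Delta'|)$. Using (4.2) for $\phi=\Delta^2$ and for $\phi=\Delta$, together with (4.3),
$$\sum_i\Delta(X_i)^2+\Big|\int\Delta\,dZ_2\Big|\lesssim\Xi.\tag{4.4}$$

By (3.1), $\widehat\theta_i-t^*(X_i)=\Delta(X_i)-\varrho(X_i)$, where $\varrho=(f'/f)(1-6f)_+$ is deterministic. Jensen's inequality and (3.5) give
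$$\int\varrho^2f\lesssim\int\lambda_0^2q_0\lesssim K.$$
They also bound both $\int\varrho^4f$ and $E(\int\varrho\,dZ_2)^2$ by $O(\int\lambda_0^4q_0)$. This is $O(K^2)$, because $\max\lambda_0\lesssim\int\mu_0^3$. Thus $\sum_i\varrho(X_i)^2$ and $\int\varrho\,dZ_2$ have second moments $O(K^2)$. Finally,
$$\|\widehat{\boldsymbol\theta}-\boldsymbol\theta\|^2-\|t^*(\mathbf X)-\boldsymbol\theta\|^2=\|\widehat{\boldsymbol\theta}-t^*(\mathbf X)\|^2+2\int(\Delta-\varrho)\,dZ_2 .$$
The theorem follows from (4.4) and Lemma 3. □

**5. Discussion.** Three questions remain. First, for $\|\boldsymbol\theta\|_\infty\le M_n$ with $1\ll M_n\ll\sqrt{\log n}$, our upper and lower bounds differ by a factor of at most $(\log\log n)^2$.

Second, optimality in Theorem 3 refers to classes of vectors. We do not show that (2.2) is tight at each $\boldsymbol\theta$, or that the lower conditions on $R^*(G_n)$ and $C_n$ in Theorem 4 are necessary.

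Third, (2.1) is a checkable stopping rule that puts the likelihood within a factor $n$ of its maximum. It is stronger than the likelihood criterion used in [5], and we do not cover all solutions of that criterion.

## APPENDIX

PROOF OF LEMMA 1. Write $\lambda,\omega$ for their values at $x$. By (3.5),
$$e^{-y^2/2}|S(x'+iy)|\le\varphi*|\sigma|(x')\lesssim\{\lambda^2(f+g+q)\}(x').\tag{A.1}$$
This proves the lemma if $q(x)<1$ or $|y|\ge\lambda$. Suppose $q(x)=1$.

In the strip $0<\Im\zeta<2\lambda$, harmonic measure from $iy$ has density
$$\varpi_y(t)=\frac{\sin(\pi y/2\lambda)}{4\lambda\{\cosh(\pi t/2\lambda)-\cos(\pi y/2\lambda)\}}\lesssim\frac{y\,e^{-|t|/\lambda}}{t^2+y^2}$$
on the lower boundary. On the upper boundary it has density $\varpi_{2\lambda-y}$, with mass $y/(2\lambda)$ and second moment $O(\lambda y)$.

Let $|x''-x|\le2/\omega$. Since $S$ is bounded in the strip, $\log|S(x''+iy)|$ is at most the harmonic average of its boundary values. On the upper boundary, (A.1) bounds these values by $O(\lambda^2+t^2)$, which contributes $O(\lambda y)$. On the lower boundary they are at most
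$$\tfrac12\log w(x+t)+O(1+|t|/\lambda)+\log\{1+(|S|/\sqrt w)(x''+t)\}.$$

The symmetric second difference of $\log w$ at $x$ with step $t$ is at most $t\int_{-t}^tV(x+v)\,dv$. Since $\log w\ge0$,
$$\int\varpi_y(t)\log w(x+t)\,dt-\log w(x)\lesssim y\int_0^\infty\frac{e^{-t/\lambda}}t\int_{-t}^tV(x+v)\,dv\,dt\lesssim y\omega .$$
Jensen's inequality now gives
$$|S(x''+iy)|\lesssim\sqrt{w(x)}\,e^{A\omega y}\{1+\varpi_y*(|S|/\sqrt w)(x'')\}.$$
Average over $x''$. The convolution of a Poisson kernel with a centered uniform density is even and nonincreasing on $(0,\infty)$. By (3.7), the average of the term in braces is therefore $O(S^\sharp(x))$. The same holds in the lower half-plane. The sub-mean-value inequality for $|S|$ on the disc of radius $1/\omega$ about $x'+iy$ completes the proof. □

PROOF OF LEMMA 2. The function $h$ is entire, and $|h(y)|\lesssim\min(\tau^5|y|^3,|y|^{-2})$ for $\Re y\ge0$. This gives $|\kappa|\lesssim\tau$. Rotating the contour of $\int_0^\infty e^{i|v|y}h(y)\,dy$ by $\pi/4$ gives $|\kappa(v)|\lesssim\tau^5v^{-4}$.

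By reflection, assume $x\ge z$, and put $r=d+1/\tau$. In $\int_0^\infty e^{ivy}h(y)\,dy$, move the contour to $[0,ir]\cup(ir+[0,\infty))$. By residues,
$$\frac2\pi\Re\int_0^\infty\frac{e^{iv(y+ir)}}{(y+ir)^2}\,dy=v-|v|.$$
Hence, for real $v$,
$$|v|-v+\kappa(v)=-\frac2\pi\int_0^re^{-tv}\Im h(it)\,dt+\frac2\pi\Re\int_0^\infty e^{iv(y+ir)}\Big\{h(y+ir)-\frac1{(y+ir)^2}\Big\}dy.\tag{A.2}$$

Set $v=u-b$ and integrate against $\varphi(x-u)\nu(du)$. Completing the square shows that
$$\Big|\int e^{(iy-t)(u-b)}\varphi(x-u)\nu(du)\Big|=\sqrt{w(x)}\,\Omega(t)\,\frac{e^{-y^2/2}|F(x-t+iy)|}{\sqrt{w(x-t)}},$$
where $\Omega(t)=\exp\{-\int_{x-t}^x(m(\xi)-b)\,d\xi\}$. We have $m(\xi)-b\ge(\xi-z)/2$ for $\xi\ge z$, and $|m-b|\lesssim\tau$ on $[z-1/\tau,z]$. Thus $\Omega(t)\lesssim e^{-td/8}$ for $0\le t\le r$.

For these $t$ we also have $e^{-td/16}\lesssim e^{-t/\lambda(x)}$, since $t\le d+1$. The function $|h(it)|e^{-td/16}$ is dominated by each of $\tau^2(1+\tau t)^{-2}$ and $\tau^5d^{-3}e^{-td/32}$, up to constants. By (3.7), the first term of (A.2) contributes
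$$O\big(\tau\sqrt{w(x)}\,(1+d/\tau)^{-4}F^\sharp(x)\big).$$

In the second term, the expression in braces is $O(r^{-2}e^{-\tau y})$. Lemma 1 at $z$ gives
$$e^{-y^2/2}|F(x-r+iy)|\lesssim\sqrt{w(x-r)}\,F^\sharp(z)e^{\tau y/2}.$$
Since $r\ge1/\tau$ and $r\ge d$, this term contributes $O(\tau\sqrt{w(x)}\,e^{-d^2/8}F^\sharp(z))$. □

PROOF OF LEMMA 3. Let $a\ge1$ be the value of $a_j$ for $Q=H_0$. For $|y-j|\le a$,
$$f(y)\ge e^{a^2-1}\varphi(a+1)\gtrsim e^{a^2/4}.$$
So the Hardy–Littlewood maximal function of $\log^{1/2}(1+f)$ at $x$ is at least a constant times $a^2/(a+|x-j|)$. The maximal theorem in $L^3$ gives $\int\mu_0^3\lesssim K$.

Return to $Q=H_0+N$ and put $\zeta_j=a_jI\{a_j>2\mu_0(j)\}$. For fixed $k$ we have $\zeta_j^k\lesssim Q(I_j)e^{-2\mu_0(j)^2}$. By (3.5), $EQ(I_j)\lesssim e^{2\lambda_0(j)^2}q_0(j)$. Hence $E\zeta_j^k\lesssim q_0(j)$. By (3.2), for $k\ge2$,
$$\mu(x)^k\lesssim\mu_0(x)^k+\sum_j\zeta_j^{2k}(1+|x-j|)^{-k}.$$
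Let $\|\cdot\|_k$ denote the norm in $L^k(P)$. It follows that $\|\lambda(x)\|_k\lesssim\lambda_0(x)$ and
$$\Big\|\int\mu^3\Big\|_2\lesssim\int\mu_0^3+\sum_jq_0(j)^{1/2}\lesssim K.$$

On each cell, $\lambda_0$ and $f+q_0$ vary by bounded factors. By Jensen's inequality and (3.5),
$$\sum_i|t^*(x)-\theta_i|^k\varphi(x-\theta_i)\lesssim\lambda_0^k(f+q_0).$$
Rosenthal's inequality therefore gives $E\eta^k\lesssim v^{k/2}+v$ for $k\ge2$, where $v=(f+q_0)/\lambda_0$.

On $U^c$ we have $v\lesssim q_0$, so $\|\lambda^3\eta\|_2\lesssim\lambda_0^3q_0^{1/4}=\mu_0^3$. On $U$ we have $v\asymp f/\lambda_0\ge1$, so $\|\lambda^5\eta^4/f^2\|_2\lesssim\lambda_0^3\lesssim\mu_0^3$. Minkowski's integral inequality finishes the proof. □

PROOF OF THEOREM 2. Constants may depend on $M$, and $n$ is large. Put $\Lambda=\log n$ and $k=\lceil\Lambda/\log\Lambda\rceil$. We use two known results, both for mixing distributions on $[-M,M]$.

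* By [5, Theorem 4], the Hellinger distance $d_n$ between $f_{\widehat G}$ and $f_{G_n}$ is at most $A\Lambda/\sqrt n$ with probability at least $1-1/n$.
* By the Bernstein inequality in [1, Section 3], every polynomial $\mathsf p$ of degree at most $J$ satisfies
$$\int(\mathsf p')^2\varphi^2/f\le(2M+1)^2(J+1)\int\mathsf p^2\varphi^2/f .$$

We work on the event where this Hellinger bound holds and $\max_i|X_i|\le3\sqrt\Lambda$, intersected with two events introduced below. The complement will have probability $O(1/\Lambda)$. By Theorem 1 and $K\lesssim\Lambda^2$, it contributes $O(\Lambda^{3/2})$ to the total regret. On our event, $H$ is supported in $[-3\sqrt\Lambda,3\sqrt\Lambda]$.

*Step 1: polynomial approximation.* The Hermite polynomials satisfy $\int\mathrm{He}_jf_G=\int u^jdG$, and $\mathrm{He}_j(x)=E(x+iY)^j$ for standard normal $Y$. The Cauchy–Schwarz inequality gives
$$\Big|\int u^jd(\widehat G-G_n)\Big|\le d_nA^j\Big\{j^j+\int u^{2j}d(\widehat G+G_n)\Big\}^{1/2}\qquad(j\ge1).$$
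For $j=4k$ this yields $\int u^{4k}d\widehat G\le M^{4k}+d_n(A\Lambda)^{2k}\le k^{2k}$. For $j\le2k$, the left side is then at most $d_n(Ak)^{j/2}$. Since $M^{2k}\le n^{-1/2}k^k$, we get $\int u^{2k}d(H+H_0)\le\sqrt n(Ak)^k$.

Let $R=R_0\sqrt k$ with fixed $R_0\ge1$, and let $H_R$ be the restriction of $H$ to $[-R,R]$. The preceding bounds imply that $m_j=\int u^jd(H_R-H_0)$ satisfies $|m_j|\le\sqrt nA^kR^j$ for all $j\ge0$. Consider
$$h_R=\frac{\varphi*H_R-f}f=\frac\varphi f\sum_jm_j\frac{\mathrm{He}_j}{j!}.$$
Cauchy's estimate for $e^{xu-u^2/2}$ on $|u|=2R$ gives $|\mathrm{He}_j^{(l)}(x)|/j!\le(2R)^{l-j}e^{2R|x|+2R^2}$. Also, $\varphi/f\lesssim e^{M|x|}/n$ and $(\varphi/f)'=-t^*\varphi/f$, with $t^*$ and its derivative bounded. Hence, with $A$ depending on $R_0$,
$$|h_R^{(l)}(x)|\le n^{-1/2}e^{Ak+3R|x|},\qquad l\le2.\tag{A.3}$$
The part $\varrho$ of the series with $j>J$ satisfies $2^{-J}$ times this bound. We can thus choose a deterministic $J\lesssim k$ such that $|\varrho^{(l)}|\le n^{-1/2}e^{x^2/8}$ for $l\le2$.

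*Step 2: distant atoms.* Let $a(x)$ be the right side of (A.3) for $R_0=1$. It is $o(1)$ uniformly on $|x|\le3\sqrt\Lambda$. There, for every $R_0\ge1$,
$$g_1:=\varphi*H_R\ge f/(1+2a).$$
Put $s=\Lambda^{1/10}$ and $S=\{f\ge s^2\Lambda\}$. This is an interval with endpoints $\pm(1+o(1))\sqrt{2\Lambda}$. Define
$$\beta=(1-s/\sqrt f)I_S,\qquad\Upsilon=\sum_i\{1-\beta(X_i)\}^2,\qquad\mathsf B(I)=\int_I\frac{\beta(1+2a)}{\sqrt f}\,dZ_1 .$$
Since $|f'/f|\ge\sqrt\Lambda$ outside $S$, we have $E\Upsilon=s^2|S|+\int_{S^c}f\lesssim\Lambda^{7/10}$.

The supremum of $|\mathsf B|$ over subintervals of a unit interval has bounded moments of every order. To see this, symmetrize and apply the Lévy and Khintchine inequalities given the data. The sum of squares that appears has bounded mean and independent bounded summands. A union bound now shows that, with probability $1-O(1/\Lambda)$,
$$|\mathsf B(I)|\le\sqrt s\,(1+|I|)\quad\text{for all intervals }I.$$
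This is our first additional event.

For $|u|\le3\sqrt\Lambda$, put $\chi_u=\varphi(\cdot-u)/\sqrt f$ and
$$\Sigma(u)=\int(1-\beta(x))\varphi(x-u)\,dx=s\int_S\chi_u+\int_{S^c}\varphi(x-u)\,dx .$$
We have $-(1+M^2)/2\le(\log\chi_u)''\le-1/2$. If the mode of $\chi_u$ lies in $S$, then $\max_S\chi_u\lesssim\int_S\chi_u$. Otherwise the maximum is attained at an endpoint of $S$, and it is $O(s^{-1}\int_{S^c}\varphi(x-u)\,dx)$. The level sets of $\chi_u$ are intervals, so
$$\int\chi_u\,d\mathsf B\le\sqrt s\Big(\max_S\chi_u+\int_S\chi_u\Big)\le\Sigma(u)/2 .$$

For $|u|\ge M$, $\Sigma(u)\gtrsim\min\{1,n^{-1/2}e^{(|u|-M)^2/4}\}$. We can therefore fix $R_0$ so that $2\int a(x)\varphi(x-u)\,dx\le\Sigma(u)/2$ for $R\le|u|\le3\sqrt\Lambda$. For such $u$,
$$\sum_i\frac{\beta(X_i)\varphi(X_i-u)}{g_1(X_i)}\le1-\Sigma(u)+2\int a(x)\varphi(x-u)\,dx+\int\chi_u\,d\mathsf B\le1 .$$

Let $\pi=1-g_1/g$, and use a subscript $i$ for evaluation at $X_i$. Integrate the last inequality against $H-H_R$. This measure has mass $\sum_i\pi_i$, because $D=1$ on its support. We obtain $\sum_i\beta_i\pi_i/(1-\pi_i)\le\sum_i\pi_i$. Hence $\sum_i\pi_i^2\le2\sum_i(1-\beta_i)\pi_i$, and
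$$\sum_i\pi_i^2\le4\Upsilon.\tag{A.4}$$

*Step 3: central atoms.* Write $h=h_R$, and let $\|\cdot\|_f$ be the norm of $L^2(f\,dx)$. By (A.3), $|h_i|\le1/2$. Since $\int(1-D)\,d(H_R-H_0)\le0$,
$$\int hf\le\sum_i\frac{(1-\pi_i)h_i}{1+h_i}\le\sum_i\Big(h_i-\frac{h_i^2}2+6\pi_i^2\Big).\tag{A.5}$$

Let $\xi_0$ be the supremum of $|\int\phi\,dZ_1|+|\int\phi\,dZ_2|$ over all $\phi$ with $|\phi|,|\phi'|\le n^{-1/2}e^{x^2/8}$. This class contains $\varrho$, $\varrho'$, $h^2$ and $(h')^2$. The $Z_l$-measure of the tail beyond $x$ has standard deviation $O(\sqrt n\,e^{-(|x|-M)_+^2/4})$. Integration by parts from the origin thus gives $E\xi_0\lesssim1$.

The function $h^\circ=h-\varrho$ lies in a deterministic linear space of dimension $J+1$, and so does its derivative. Expansion in orthonormal bases gives a variable $\xi_1$, with $E\xi_1^2\lesssim k$, such that
$$\Big|\int h^\circ dZ_1\Big|\le\xi_1\|h^\circ\|_f,\qquad\Big|\int(h^\circ)'dZ_2\Big|\le\xi_1\|(h^\circ)'\|_f .$$
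We have $\|\varrho\|_f+\|\varrho'\|_f\lesssim1$. The cited Bernstein inequality gives $\|(h^\circ)'\|_f\lesssim\sqrt k\|h^\circ\|_f$. By (A.4) and (A.5),
$$\|h\|_f^2\lesssim\xi_2:=1+\xi_0+\xi_1^2+\Upsilon,\qquad E\xi_2\lesssim k.$$
Consequently,
$$\sum_i\{h_i^2+(h_i')^2\}+\Big|\int h'\,dZ_2\Big|\lesssim k\xi_2.\tag{A.6}$$

*Step 4: the regret.* We have $\widehat\theta_i-t^*(X_i)=h_i'/(1+h_i)+\phi_i$, where $\phi=(\log(g/g_1))'$. Since $|t^*-\theta_i|\le2M$, (A.6) controls the first summand in both the squared and the cross term of the regret. Its contribution is $O(k^2)$.

The function $\phi$ is $\pi$ times the difference of the posterior means under $H-H_R$ and $H_R$. Therefore $|\phi|+|\pi'|\lesssim\sqrt\Lambda\,\pi$ and $|\phi'|\lesssim\Lambda\pi$. By (A.4),
$$\sum_i\phi_i^2+\Big|\int_{S^c}\phi\,dZ_2\Big|\lesssim\Lambda\Upsilon .$$

Cut $S$ into cells of length of order $\Lambda^{-1/2}$. Our second additional event is that each cell contains at least half its expected count. Its probability is $1-O(1/\Lambda)$ by Chernoff's bound. On it, $\int_S\pi^2f\lesssim\Upsilon$. The argument for (4.2), with $\eta_2$ defined from these cells, gives
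$$\Big|\int_S\phi\,dZ_2\Big|\lesssim\Lambda\sqrt\Upsilon\Big(\int_S\eta_2^2/f\Big)^{1/2},\qquad E\int_S\eta_2^2/f\lesssim1 .$$
The total regret is thus $O(k^2+\Lambda^{17/10})=O(k^2)$. □

PROOF OF THEOREM 3. *Upper bounds.* The first row is Theorem 2. For $r\ge1$ we have $\log^{3/2}(1+y)\lesssim\log^{3/2}(1+r)+y/r$. Use $r=n/M$ on $|x|\le3M$, and $\log^{3/2}(1+f)\lesssim f$ elsewhere. This gives
$$K\lesssim M\log^{3/2}(1+n/M)\qquad\text{if }\|\boldsymbol\theta\|_\infty\le M,\ \sqrt{\log n}\le M\le n.\tag{A.7}$$
The second and third rows follow from Theorem 1.

For $\boldsymbol\theta\in\Theta^w_{p,C}$, the range $|x|\le4\sqrt{\log n}$ contributes $O(\log^2n)$ to $K$. Each subsequent dyadic shell $r<|x|\le2r$ has $f$-mass $\mathsf m\lesssim T^{1+p}r^{-p}+e^{-r^2/16}$. By Jensen's inequality, it contributes $O(r^{1-\gamma}\mathsf m^\gamma)$ for any fixed $0<\gamma\le1$. Take $\gamma=1/(2+2p)$ for $r\le T$ and $\gamma=1$ for $r>T$. Summation gives, for every $C>0$,
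$$K\lesssim T+(\log n)^2.\tag{A.8}$$

*Lower bounds.* Theorem 1 of [9] concerns i.i.d. means with an unknown prior $G$. It bounds the minimax value of $E\|\widetilde{\boldsymbol\theta}-\boldsymbol\theta\|^2-nR^*(G)$ from below:

* by a multiple of $(\log n/\log\log n)^2$, over priors on $[-M,M]$;
* by a multiple of $(\log n)^2$, over priors with $G\{|u|>t\}\le2e^{-t^2/(2v)}$ for all $t>0$.

Here $M>0$ and $v>0$ are fixed. Since $ER^*(G_n)\le R^*(G)$, the first row follows.

Now take $v=\sigma^2/100$. By Rosenthal's inequality, the sampled means lie in the third class with $\alpha=2$, except with probability $O(n^{-3})$. Estimators may be clipped at $\pm\sigma\sqrt{\log2n}$, and the exceptional event then contributes $o(1)$. This proves the case $\alpha=2$. With $\sigma^2=1/2$, it also proves the second row for $M\asymp\sqrt{\log n}$.

By the minimax theorem, for large $m$ there is thus a prior $\Pi_m$ on $[-\sqrt{\log m},\sqrt{\log m}]^m$ with the following property. Its total Bayes risk exceeds $E_{\Pi_m}mR^*(G_m)$ by a multiple of $\log^2m$.

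Let $A_2$ be a large constant, and suppose $M\ge A_2\sqrt{\log n}$ and $A_2M\le s\le n$. Put $m=\lfloor s/M\rfloor$ and $W=3\sqrt{\log m}$. Place $b=\lfloor M/(4W)\rfloor$ disjoint intervals of length $2W$ in $[M/2,M]$. At the center of each, place an independent translate of a draw from $\Pi_m$. Set the remaining means to zero. The Bayes risks of the groups add.

Consider the separable rule that uses each group's oracle on its interval, equals $0$ for $x<M/4$, and equals $x$ elsewhere. An observation from a group leaves its interval only if its noise $Y$ exceeds $2\sqrt{\log m}$ in absolute value. Its error is then at most $2W+4|Y|$. This adds $O(1)$ to the risk of each group. The zero means add $O(1)$ in total.

Hence the minimax total regret, over vectors with $\|\boldsymbol\theta\|_\infty\le M$ and at most $s$ nonzero entries, is at least of order
$$b\log^2m\asymp M\log^{3/2}(s/M).$$
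The remaining cases follow from three choices:

* For the second row, take $s=n$, reducing $M$ to $n/A_2$ if necessary.
* For the third row with $\alpha<2$, take $s=\sqrt n$ and $M=\sigma(\frac12\log n)^{1/\alpha}$.
* For the fourth row, take $s=T$ and $M=T/A_2$. □

PROOF OF THEOREM 4. Part (i) follows from Theorem 1, (A.7), the bound $K\lesssim n$ and the translation invariance of $K$.

For (ii), let $\mathscr R=\sup\{R^*(G):\int|u|^pdG\le C_n^p\}$. We use two results of Donoho and Johnstone [2], as recorded in [5, Section 2.7]. First,
$$\mathscr R\gtrsim\mathscr J:=\min\big[1,\ C_n^{p\wedge2}\{1\vee2\log(1/C_n^p)\}^{(1-p/2)_+}\big].$$
Second, the minimax risk is $(1+o(1))\mathscr R$ if $p\ge2$, or if $p<2$ and $nC_n^p/(\log n)^{p/2}\to\infty$.

Our lower condition on $C_n$ gives $(\log n)^2=o(n\mathscr J)$. If $C_n\le1$, then $T\le(n\mathscr J)^{1/(1+p)}$. If $C_n>1$, then $\mathscr J=1$ and $T=n(C_n/n)^{p/(1+p)}$. So $C_n/n\to0$ implies $T=o(n\mathscr J)$. Since $R^*(G_n)\le\mathscr R$, sufficiency follows from Theorem 1 and (A.8).

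Conversely, suppose $C_n\ge\epsilon n$ along a subsequence, for some $\epsilon>0$. Draw the means independently from the uniform distribution $G$ on $[0,\epsilon n]$. Then
$$n^{-1}E\|t_G^*(\mathbf X)-\mathbf X\|^2=1-R^*(G)\to0 .$$
The average Bayes risk of the GMLEB is $R^*(G)+n^{-1}E\|\widehat{\boldsymbol\theta}-t_G^*(\mathbf X)\|^2$, while the minimax risk is at most 1. It therefore suffices to show that $E\|\widehat{\boldsymbol\theta}-\mathbf X\|^2\gtrsim n$.

Fix a large integer $b$. Call $X_i$ *paired* if two conditions hold:

* exactly one other observation $X_j$ lies within distance $b$, and $1/2\le X_j-X_i\le1$;
* at most $r^3$ observations lie within distance $r$, for every integer $r\ge b$.

The first condition has probability bounded away from zero. Given the first, the second has probability at least $1/2$ for large $b$, by Markov's inequality.

At an atom $u$ of $H$ we have $D=1$, $D'=0$ and $D''\le0$. So the weights $p_l(u)$ define a distribution on the data with mean $u$ and variance at most 1. If $X_i$ is paired and $|u-X_i|\le b/2$, this forces $u$ to lie within $3/b$ of $[X_i,X_j]$. By (3.1), the other atoms change $\widehat\theta_i$ and $\widehat\theta_j$ by amounts that tend to zero as $b\to\infty$.

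The Bayes rule of a prior on an interval of length $1+6/b$ has slope at most $(1+6/b)^2/4$. For large $b$, therefore, $\widehat\theta_j-\widehat\theta_i\le(X_j-X_i)/2$. It follows that $|\widehat\theta_i-X_i|+|\widehat\theta_j-X_j|\ge1/4$. The pairs are disjoint and their expected number is of order $n$, which proves the claim. □
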